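\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\X}{\mathrm X}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\ev}{[\mathrm{ev}]}
\newcommand{\od}{[\mathrm{odd}]}
\newcommand{\im}{\mathrm i}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Nre}{N_{\mathrm{re}}}
\newcommand{\Ncx}{N_{\mathrm{cx}}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
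\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Instability of Taylor--Green vortices of every aspect ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional Taylor--Green vortex is a spectrally unstable steady state of the Euler equations for every aspect ratio $r\ge1$ of its cells. There is a threshold $r_c\in[\sqrt5,\sqrt6)$ such that, for $r\le r_c$, the spectrum off the imaginary axis is exactly one quadruple of simple non-real eigenvalues, while real unstable eigenvalues exist for every $r>r_c$. For square cells the quadruple was obtained by Cao-Labora, Colombo, Dolce and Ventura with computer assistance. Our proof uses no computer: we rule out embedded eigenvalues of non-positive energy by means of an integral along a separatrix, and then apply Pontryagin's theorem. We also show that, for all $m,n\geq1$, the number of unstable eigenvalues of the $(m,n)$ Taylor--Green vortex is comparable to $m^2+n^2$.
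\end{abstract}

\maketitle

\section{Introduction}

On a flat two-dimensional torus, the vorticity $\omega$ and the stream function $\psi$ of an ideal fluid solve the Euler equations
\begin{equation}\label{euler}
\partial_t\omega+\{\psi,\omega\}=0,\qquad \Delta\psi=\omega,\qquad\text{where }\{f,g\}:=\partial_xf\,\partial_yg-\partial_yf\,\partial_xg .
\end{equation}
The \emph{Taylor--Green vortex of aspect ratio} $r\geq1$ is the steady solution $\psi=-\sin(x)\sin(ry)$ on the torus with periods $2\pi$ and $2\pi/r$. It consists of four counter-rotating rectangular cells. Even for $r=1$ its stability was settled only recently. The question appears in the survey \cite{DE}, an unstable mode was computed by Zhao, Protas and Shvydkoy \cite{ZPS}, and a computer-assisted proof was given by Cao-Labora, Colombo, Dolce and Ventura \cite{CCDV}.

We linearize \eqref{euler} at this state and rescale $y$ and $t$ by the factor $r$. This gives the equation $\partial_tw=\cL_rw$ in the space $L^2_0(\TT^2)$ of mean-free functions on $\TT^2=\RR^2/2\pi\ZZ^2$, with
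\begin{equation}\label{Lr}
\begin{gathered}
\cL_r:=\cJ(\Id-\cK_r),\\
\cJ:=\cos x\sin y\,\partial_y-\sin x\cos y\,\partial_x,\qquad \cK_r:=(1+r^2)(-\partial_x^2-r^2\partial_y^2)^{-1}.
\end{gathered}
\end{equation}
Both $\cJ$ and $\cL_r$ have domain $\{w\in L^2_0:\cJ w\in L^2\}$. An eigenvalue is \emph{unstable} if its real part is positive, and eigenvalues are always counted with algebraic multiplicity. Our main result is the following.

\begin{theorem}\label{thm:main}
The operator $\cL_r$ has an unstable eigenvalue for every $r\ge1$. More precisely, there is $r_c\in[\sqrt5,\sqrt6)$ such that the following hold.
\begin{enumerate}[label=\roman*)]
\item If $1\le r<\sqrt8$, then $\sigma(\cL_r)\setminus(\RR\cup\im\RR)$ consists of four simple eigenvalues $\pm\lambda_r,\pm\bar\lambda_r$, and
\[
\Re\lambda_r>0,\qquad \Big|\lambda_r-\frac\im2\Big|\le\sqrt{\frac{3r^2}{8(4+r^2)}} .
\]
If $r\geq\sqrt8$, this set is either empty or one quadruple of simple eigenvalues.
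\item $\cL_r$ has a nonzero real eigenvalue if and only if $r>r_c$.
\item The number of positive eigenvalues of $\cL_r$ is $2r+o(r)$ as $r\to\infty$.
\end{enumerate}
In particular, $\sigma(\cL_r)\setminus\im\RR=\{\lambda_r,\bar\lambda_r,-\lambda_r,-\bar\lambda_r\}$ for $1\le r\le r_c$, and this range is optimal.
\end{theorem}

For $r=1$, the last assertion is the description of the spectrum in \cite[Theorem 1.1]{CCDV}, which we thus obtain by hand. The same paper considers the $(m,n)$ \emph{vortices} $\psi=-\sin(mx)\sin(ny)$ on $\TT^2$. It proves their instability when $m=n$, and when $n/m$ satisfies a condition that makes a certain Morse index odd \cite[Remark 5.1 and Theorem 5.2]{CCDV}. Its authors also expect these vortices to have many further unstable modes. We remove the condition on $(m,n)$ and determine the order of the number of such modes.

\begin{theorem}\label{thm:mn}
Let $N_{m,n}$ be the number of unstable eigenvalues in $L^2_0(\TT^2)$ of the linearization of \eqref{euler} at $\psi=-\sin(mx)\sin(ny)$. There are absolute constants $c,C>0$ such that
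\[
c\,(m^2+n^2)\le N_{m,n}\le C\,(m^2+n^2)\qquad\text{for all integers }m,n\ge1 .
\]
\end{theorem}

Our argument for $\Re\lambda_r>0$ is by contradiction and gives no numerical lower bound. In particular, we do not recover the enclosure $\lambda_1\in[0.1,0.17]+\im[0.57,0.63]$ of \cite{CCDV}. We also leave open whether the non-real quadruple survives for $r\ge\sqrt8$.

\subsection{Instability from the absence of embedded eigenvalues}
The linear dynamics conserves the energy $\langle(\Id-\cK_r)w,w\rangle$, which has finitely many negative directions. On an invariant subspace where this form is nondegenerate and indefinite, Pontryagin's theorem provides an eigenfunction of non-positive energy. As noted in \cite[Remark 4.5]{CCDV} for $r=1$, there are then two possibilities: the flow is unstable, or the eigenvalue is embedded in the imaginary axis. The main new step of this paper is to exclude the second one.

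Suppose that the eigenvalue is $\im\nu$ with $\nu>0$. The period of the streamlines diverges at the boundary of a cell, so infinitely many of them are resonant with $\nu$. On each of these, one Fourier coefficient of the perturbed stream function $\phi$ must vanish. In the limit we obtain a condition on a single side of the cell, which for smooth $\phi$ reads
\[
\int_0^\pi\partial_y\phi(0,y)\,\big(\tan(y/2)\big)^{-\im\nu}\,dy=0 .
\]
We expand this condition in the Fourier coefficients $\phi_{j,k}$. By the eigenvalue equation, the four lowest modes contribute exactly $\frac13(1+8\nu^2)\phi_{0,1}$, after normalization. The sign of the energy makes the remaining modes too small to cancel this term.

This argument works for $r<\sqrt8$. In another invariant subspace, a variational criterion yields a real unstable eigenvalue for $r>r_c$. Since $r_c<\sqrt8$, the two ranges cover all aspect ratios.

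\subsection{Related literature}
The conserved energy goes back to Arnold \cite{Arn}. General index theorems relating its negative directions to the spectrum can be found in \cite{KP,LZ1}. Criteria for real unstable eigenvalues of plane flows are due to Lin \cite{Lin1}, and were put in Birman--Schwinger form by Latushkin and Vasudevan \cite{LV}. Section~\ref{sec:abstract} contains variants of these known tools, of the Jones--Grillakis count \cite{Jon,Gri}, and of the criterion of Lin and Zeng for separable systems \cite{LZ2}. For the passage from spectral to nonlinear instability we refer to \cite{Lin2} and \cite[Corollary 1.2]{CCDV}.

From \cite{CCDV} we take the splitting into eight invariant subspaces and the idea of locating an eigenvalue through its energy: Lemma~\ref{lem:disc} extends \cite[Lemma 4.4]{CCDV}. An integral along the separatrix also occurs in \cite[Remark 4.11]{CCDV}, in a heuristic discussion of the regularity of the unstable eigenfunction.

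The vanishing of resonant Fourier coefficients is a standard way to study embedded eigenvalues; see \cite{HRSS} for the Vlasov--Poisson system. Our passage to the separatrix is modelled on the convergence of subharmonic Melnikov functions \cite[Section 4.6]{GH}. Finally, Dahne and Jia \cite{DJ} recently proved a limiting absorption principle and inviscid damping for the flow $\cos x+\cos y$. After a change of variables, this is the restriction of $\cL_1$ to the frequencies $(j,k)$ with $j+k$ even, where the energy is non-negative. The quadruple of Theorem~\ref{thm:main} belongs to the complementary subspace.

\section{Stability in reversible Hamiltonian operators}\label{sec:abstract}

This section collects the abstract facts used later. We prove all of them except Pontryagin's theorem.

\begin{definition}\label{def:rev}
An operator $\cL=\cJ\cH$ on a complex Hilbert space $\X$ is a \emph{reversible Hamiltonian operator} if:
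\begin{enumerate}[label=\roman*)]
\item $\cJ$ is skew-adjoint;
\item $\cH=\Id-\cK$, where $\cK$ is compact, non-negative and injective, $\Ran\cK\subset D(\cJ)$, and $\cJ\cK$ is compact;
\item there is $\cS=\cS^*=\cS^{-1}$ with $\cS\cJ=-\cJ\cS$ and $\cS\cK=\cK\cS$.
\end{enumerate}
\end{definition}

By the analytic Fredholm theorem, $\sigma(\cL)\setminus\im\RR$ consists of isolated eigenvalues of finite multiplicity. It is symmetric under $\lambda\mapsto-\lambda$, because $\cS\cL\cS=-\cL$. We denote by $N$, $\Nre$ and $\Ncx$ the numbers of eigenvalues in $\{\Re\lambda>0\}$, in $(0,\infty)$ and in the open first quadrant, respectively.

We set $\X_\pm:=\Ker(\cS\mp\Id)$ and $[f,g]:=\langle\cH f,g\rangle$. If $\mathrm Y$ is a closed $\cH$-invariant subspace, $\ind(\mathrm Y)$ is the number of negative eigenvalues of $\cH|_{\mathrm Y}$. Finally, $P$ is the orthogonal projection onto $\Ker\cJ$ and $Q:=\Id-P$. Both commute with $\cS$.

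\subsection{Negative directions and eigenvalues}

\begin{lemma}\label{lem:index}
Every eigenvector $w$ whose eigenvalue lies outside $\im\RR$ satisfies $[w,w]=0$. Moreover,
\[
N\le\ind(\X),\qquad \Ncx\le\min\{\ind(\X_+),\ind(\X_-)\}.
\]
\end{lemma}

\begin{proof}
For $f,g\in D(\cL)$ we have
\[
(\lambda+\bar\lambda')[f,g]=-[(\cL-\lambda)f,g]-[f,(\cL-\lambda')g].
\]
By induction on the length of the Jordan chains, the generalized eigenspaces of $\lambda$ and $\lambda'$ are $[\cdot,\cdot]$-orthogonal whenever $\lambda+\bar\lambda'\ne0$. This gives the first claim.

If the form vanishes on a subspace $E\subset\mathrm Y$ and $E\cap\Ker\cH=\{0\}$, then $\dim E\le\ind(\mathrm Y)$. Indeed, a vector of $E$ orthogonal to the negative eigenspaces of $\cH|_{\mathrm Y}$ lies in $\Ker\cH$. Since $\Ker\cH\subset\Ker\cL$, this applies to the sum of the unstable generalized eigenspaces, and $N\le\ind(\X)$.

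Let now $E$ be the sum of the generalized eigenspaces of the open first quadrant. Then $\cS E$ corresponds to the third quadrant, so the form vanishes on $E\oplus\cS E$. Its subspaces $(\Id\pm\cS)E\subset\X_\pm$ have dimension $\Ncx$, and the last inequality follows.
\end{proof}

The next test is of Vakhitov--Kolokolov type; compare \cite{KP}.

\begin{lemma}\label{lem:test}
Assume $\ind(\X)=1$. Suppose that $F=\cH G\in D(\cJ)$ satisfies $\cH\cJ F=0$ and $[G,G]<0$. Then $N=0$.
\end{lemma}

\begin{proof}
Let $\cL w=\lambda w$ with $\Re\lambda>0$. Then $\lambda[w,G]=\langle\cJ\cH w,F\rangle=-\langle w,\cH\cJ F\rangle=0$, so $w$ belongs to $\mathrm Z:=\{f:[f,G]=0\}$. The form is non-negative on $\mathrm Z$, because $\ind(\X)=1$. As $[w,w]=0$, the Cauchy--Schwarz inequality gives $[w,f]=0$ for all $f\in \mathrm Z$. Since $\X=\mathrm Z\oplus\CC G$, we get $\cH w=0$, and hence $w=0$.
\end{proof}

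Pontryagin's theorem \cite{Pon,AI} states that a self-adjoint operator in a Pontryagin space with $\kappa$ negative squares has a $\kappa$-dimensional non-positive invariant subspace contained in its domain. If $\cH$ is invertible, $(\X,[\cdot,\cdot])$ is such a space, with $\kappa=\ind(\X)$. The adjoint of $\cL$ in this space is $\cH^{-1}\cL^*\cH=-\cL$. Applying the theorem to $\im\cL$ gives the following.

\begin{lemma}[Pontryagin]\label{lem:pont}
If $\cH$ is invertible and $\ind(\X)\ge1$, then $\cL$ has an eigenvector $w\ne0$ with $[w,w]\le0$.
\end{lemma}

\subsection{Counting real eigenvalues}
Let $p$ be the number of eigenvalues of $\cK^{1/2}Q\cK^{1/2}|_{\X_+}$ in $(1,\infty)$. Let $q$ be the number of eigenvalues of $\cK|_{\X_-}$ in $[1,\infty)$.

\begin{proposition}\label{prop:count}
We have $\Nre\ge p-q$.
\end{proposition}

\begin{proof}
For $\lambda>0$ set $\cR_\lambda:=\cJ(\cJ-\lambda)^{-1}$. By the spectral theorem, $\|\cR_\lambda\|\le1$, and $\cR_\lambda$ tends strongly to $Q$ as $\lambda\to0$ and to $0$ as $\lambda\to\infty$. Also $\cR_\lambda^*=\cS\cR_\lambda\cS$. Hence
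\[
A_\lambda:=\cS\big(\Id-\cK^{1/2}\cR_\lambda\cK^{1/2}\big)
\]
is self-adjoint and, by compactness of $\cK$, extends to a norm-continuous family on $[0,\infty]$. If $A_\lambda z=0$ with $0<\lambda<\infty$, then $w:=\cR_\lambda\cK^{1/2}z$ satisfies $\cK^{1/2}w=z$. Therefore $w=(\cJ-\lambda)^{-1}\cJ\cK w$, that is, $\cL w=\lambda w$. Thus $\dim\Ker A_\lambda\le\dim\Ker(\cL-\lambda)$.

Let $V$ be the finite-dimensional spectral subspace of $\cK$ for $[1,\infty)$. Since $\|\cK|_{V^\perp}\|<1$, the compression of $A_\lambda$ to $V^\perp$ is invertible. The Schur complement $B_\lambda:V\to V$ is then Hermitian and continuous on $[0,\infty]$, and $\dim\Ker B_\lambda=\dim\Ker A_\lambda$.

The matrix $B_\infty=\cS|_V$ is invertible and has exactly $q$ negative eigenvalues. The operator $A_0$ preserves $\X_\pm$. Its restriction to $\X_+$ has $p$ negative eigenvalues, and its compression to $\X_+\cap V^\perp$ is positive definite. So $B_0$ has at least $p$ negative eigenvalues. Consequently, at least $p-q$ of the ordered eigenvalues of $B_\lambda$ vanish somewhere in $(0,\infty)$.
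\end{proof}

\begin{corollary}\label{cor:real}
\begin{enumerate}[label=\roman*)]
\item Assume $q=0$. If $\|\cK^{1/2}Q\|\le1$, then $N=0$. Otherwise $\Nre\ge1$.
\item Let $0<\theta<1$, and let $\cW\subset\X_+$ be an orthonormal set of eigenvectors of $\cK$ with eigenvalues at least $1/\theta$. Then
\[
\Nre\ge\#\cW-\frac1{1-\theta}\sum_{e\in\cW}\|Pe\|^2-q .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
i) If $\|\cK^{1/2}Q\|\le1$, then $Q\cH Q\ge0$. An unstable eigenvector satisfies $w=Qw$ and $[w,w]=0$. Hence $Q\cH w=0$ and $\cL w=0$, which is absurd. Otherwise $\cK^{1/2}Q\cK^{1/2}$ has an eigenvalue larger than $1$. It cannot come from $\X_-$, since $q=0$. So $p\ge1$.

ii) The compression of $P$ to the span of $\cW$ has trace $\sum\|Pe\|^2$. Thus at most $(1-\theta)^{-1}\sum\|Pe\|^2$ of its eigenvalues are $\ge1-\theta$. Let $f\neq0$ lie in the span of the remaining eigenvectors, and let $z=\cK^{-1/2}f$. Then $\|Q\cK^{1/2}z\|^2>\theta\|f\|^2\ge\|z\|^2$. The min-max principle bounds $p$ from below, and Proposition~\ref{prop:count} concludes.
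\end{proof}

\section{Stable subspaces and the onset of real eigenvalues}\label{sec:real}

From now on $s:=r^2$ and $\cH=\Id-\cK_r$. At the frequency $(j,k)\neq(0,0)$, the symbol of $\cH$ is
\begin{equation}\label{symbol}
\frac{j^2-1+s(k^2-1)}{j^2+sk^2}.
\end{equation}
It is negative exactly at $(0,\pm1)$ and at $(j,0)$ with $0<j^2<1+s$. It vanishes exactly at $(\pm1,\pm1)$ and at $(j,0)$ with $j^2=1+s$.

\subsection{Invariant subspaces of $\cL_r$}
The operator $\cJ$ preserves parity in $x$ and in $y$, and it shifts frequencies by $(\pm1,\pm1)$. As in \cite[Section 3.1]{CCDV}, $L^2_0(\TT^2)$ is therefore the orthogonal sum of the eight invariant subspaces
\[
(\mathrm A_x\mathrm B_y)^{\ev},\quad(\mathrm A_x\mathrm B_y)^{\od},\qquad \mathrm A,\mathrm B\in\{\Ev,\Odd\}.
\]
Here $\mathrm A$ and $\mathrm B$ give the parity in each variable, and the superscript gives the parity of $j+k$ on the Fourier support. Definition~\ref{def:rev} holds on the whole space and on each subspace, with $\cS f(x,y):=f(x,y+\pi)$. Thus $\X_+$ and $\X_-$ correspond to even and odd $k$.

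\begin{lemma}\label{lem:onequad}
For every $r\ge1$, we have $\Ncx\le1$ on $(\Ev_x\Ev_y)^{\od}$ and $\Ncx=0$ on the other seven subspaces.
\end{lemma}

\begin{proof}
The only negative directions with $k$ odd are $\cos y\in(\Ev_x\Ev_y)^{\od}$ and $\sin y\in(\Ev_x\Odd_y)^{\od}$. The latter space has no negative direction with $k$ even. The claim follows from Lemma~\ref{lem:index}.
\end{proof}

\begin{lemma}\label{lem:stable}
If $1\le s\le6$, then $N=0$ on each of the six subspaces other than $(\Ev_x\Ev_y)^{\od}$ and $(\Odd_x\Ev_y)^{\od}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:index}, only subspaces containing a negative direction need to be considered. In each of them we apply Lemma~\ref{lem:test} to an explicit $F$, obtaining $G$ by dividing the Fourier coefficients of $F$ by \eqref{symbol}.

In $(\Ev_x\Odd_y)^{\od}$ the only negative direction is $\sin y$. Take $F=\frac\pi4\sgn(\sin y)=\sum_{k\ge1\text{ odd}}k^{-1}\sin ky$. Then $\cJ F=0$ and
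\[
\frac{[G,G]}{2\pi^2}=\sum_{k\ge1\text{ odd}}\frac1{k^2-1-1/s}\le-s+\frac87\sum_{k\ge3\text{ odd}}\frac1{k^2-1}=-s+\frac27<0 .
\]

The spaces $(\Ev_x\Ev_y)^{\ev}$ and $(\Odd_x\Ev_y)^{\ev}$ have no negative direction if $s\le3$. If $3<s\le6$ they have one each, namely $\cos2x$ and $\sin2x$. Take, respectively,
\[
F=\sum_{l\ge1}\frac{\cos2lx}l=-\log|2\sin x|,\qquad F=\sum_{l\ge1}\frac{\sin2lx}l .
\]
The second function is $\pi$-periodic and equals $\frac\pi2-x$ on $(0,\pi)$. The factor $\sin x$ in $\cJ$ removes the singularities of $\partial_xF$. In the sense of distributions, $\cJ F=\cos x\cos y$ in the first case and $\cJ F=\sin x\cos y$ in the second. Both functions lie in $\Ker\cH$, and in both cases
\[
\frac{[G,G]}{8\pi^2}=\sum_{l\ge1}\frac1{4l^2-1-s}\le-\frac13+\sum_{l\ge2}\frac1{4l^2-9}=-\frac13+\frac{23}{90}<0 .
\]
The remaining three subspaces have no negative direction.
\end{proof}

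\subsection{The critical aspect ratio}

\begin{proposition}\label{prop:rc}
There is $r_c\in[\sqrt5,\sqrt6)$ such that, on $(\Odd_x\Ev_y)^{\od}$, we have $N=0$ for $1\le r\le r_c$ and $\Nre\ge1$ for $r>r_c$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The stable set is an interval.} In this space the frequencies with $k$ odd have $|j|\ge2$, so $q=0$ and Corollary~\ref{cor:real}~i) applies. The projection $Q$ does not depend on $r$. With $\tau=1/(1+s)$, the symbol of $\cK_r$ is $(\tau j^2+(1-\tau)k^2)^{-1}$, which is convex in $\tau$. Hence
\[
I:=\big\{s\ge1:\ \langle\cK_rw,w\rangle\le\|w\|^2\ \text{ for all }w\in\Ran Q\big\}
\]
is a closed interval. We have $N=0$ for $s\in I$ and $\Nre\ge1$ for $s\notin I$. It remains to show that $[1,5]\subset I$ and $6\notin I$.

\textbf{Step 2. Stability for $s\le5$.} The only negative direction is $\sin x$. We apply Lemma~\ref{lem:test} to the following element of $\Ker\cJ$:
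\begin{align*}
F&=\frac\pi4\sgn(\sin x)+\frac{3\pi}4\sin x\,|\sin y|\\
&=\frac52\sin x+\sum_{j\ge3\text{ odd}}\frac{\sin jx}j-3\sum_{k\ge2\text{ even}}\frac{\sin x\cos ky}{k^2-1}.
\end{align*}
By \eqref{symbol},
\[
\frac{[G,G]}{2\pi^2}=-\frac{25}{4s}+\sum_{j\ge3\text{ odd}}\frac1{j^2-1-s}+\frac92\sum_{k\ge2\text{ even}}\frac{k^2+1/s}{(k^2-1)^3}.
\]
The first sum is at most $\frac13+\sum_{j\ge5\text{ odd}}(j^2-9)^{-1}=\frac{35}{72}$. For the second, we use $k^2+\frac1s\le(1+\frac1{4s})k^2$ and $\sum_{k\ge2\text{ even}}k^2(k^2-1)^{-3}=\pi^2/64$. Since $9\pi^2/128<7/10$, we obtain
\[
\frac{[G,G]}{2\pi^2}<-\frac{25}{4s}+\frac12+\frac7{10}\Big(1+\frac1{4s}\Big)<\frac65-\frac6s\le0 .
\]
So $N=0$, and therefore $s\in I$.

\textbf{Step 3. Instability for $s=6$.} The function
\[
w=4\cJ(\sin2x\cos y)=\sin x-3\sin3x+3\sin x\cos2y-\sin3x\cos2y
\]
belongs to $\Ran Q$, and
\[
\frac{[w,w]}{2\pi^2}=-6+9\cdot\frac29+\frac92\cdot\frac{18}{25}+\frac12\cdot\frac{26}{33}=-\frac{19}{25}+\frac{13}{33}<0 .
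\]
Hence $6\notin I$.
\end{proof}

\section{Proof of the oscillatory instability}\label{sec:osc}

We now study the last subspace, $\X:=(\Ev_x\Ev_y)^{\od}$, in the range $1\le s<8$. By \eqref{symbol}, $\cH$ is invertible on $\X$, and its negative directions are $\cos x$ and $\cos y$. The key fact is the following.

\begin{proposition}\label{prop:noembedded}
Let $1\le s<8$. If $w\in\X\setminus\{0\}$ satisfies $\cL_rw=\lambda w$ with $\lambda\in\im\RR$, then $[w,w]>0$.
\end{proposition}

\subsection{Eigenfunctions of non-positive energy}
Let $w\in\X\setminus\{0\}$ satisfy $\cL_rw=\lambda w$ and $[w,w]\le0$, for some $\lambda\in\CC$. Write
\[
w=(-\partial_x^2-s\partial_y^2)\phi,\qquad \phi=\sum_{j+k\text{ odd}}\phi_{j,k}e^{\im(jx+ky)}\in H^2(\TT^2).
\]
The coefficients $\phi_{j,k}$ are even in $j$ and in $k$. The function $g:=\cH w=w-(1+s)\phi$ solves
\begin{equation}\label{eig}
\cJ g=\lambda w,\qquad\text{or equivalently}\qquad(\cJ-\lambda)g=\lambda(1+s)\phi .
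\end{equation}
We introduce the notation
\begin{gather*}
a:=\phi_{0,1},\qquad b:=\phi_{1,0},\qquad e_{j,k}:=\frac{(j^2+sk^2)(j^2+sk^2-1-s)}s,\\
\Lambda:=\{(j,k)\in\ZZ^2:k\ge1,\ j+k\text{ odd}\}\setminus\{(0,1),(\pm2,1),(\pm1,2)\},\qquad
\cE:=\sum_\Lambda e_{j,k}|\phi_{j,k}|^2 .
\end{gather*}
Note that $e_{j,k}>0$ on $\Lambda$.

\begin{lemma}\label{lem:disc}
We have $(a,b)\ne(0,0)$ and
\begin{gather}
3\phi_{2,1}=2\lambda b-a,\qquad 3\phi_{1,2}=-(2\lambda a+b),\label{low}\\
|2\lambda b-a|^2+3|2\lambda a+b|^2+\cE\le|a|^2+|b|^2,\label{cone}\\
\min_\pm\Big|\lambda\pm\frac\im2\Big|\le\sqrt{\frac{3s}{8(4+s)}}<\frac12 .\label{disc}
\end{gather}
\end{lemma}

\begin{proof}
We test $\cJ g=\lambda w$ against $\cos x$ and $\cos y$, using
\[
2\cJ\cos x=\cos y-\cos2x\cos y,\qquad2\cJ\cos y=-\cos x+\cos x\cos2y .
\]
This gives $2\lambda w_{1,0}=g_{2,1}-g_{0,1}$ and $2\lambda w_{0,1}=g_{1,0}-g_{1,2}$. These identities are \eqref{low}, because
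\[
w_{1,0}=b,\quad w_{0,1}=sa,\quad g_{0,1}=-a,\quad g_{1,0}=-sb,\quad g_{2,1}=3\phi_{2,1},\quad g_{1,2}=3s\phi_{1,2}.
\]
Next, $[w,w]=4\pi^2s\sum e_{j,k}|\phi_{j,k}|^2$ and $e_{1,0}=e_{0,1}=-1$. By \eqref{low}, the condition $[w,w]\le0$ reads
\begin{equation}\label{cone2}
c_1|2\lambda b-a|^2+c_2|2\lambda a+b|^2+\cE+\sum_{j\ge3\text{ odd}}e_{j,0}|\phi_{j,0}|^2\le|a|^2+|b|^2,
\end{equation}
where
\[
c_1=\frac29e_{2,1}=\frac{2(4+s)}{3s},\qquad c_2=\frac29e_{1,2}=\frac{2(1+4s)}3 .
\]
For $1\le s<8$ we have $1<c_1\le\frac{10}3\le c_2$, and $e_{j,0}>0$ for $j\ge3$. This proves \eqref{cone}, and shows that $a=b=0$ would force $w=0$.

Finally, the map $(a,b)\mapsto(2\lambda a+b,2\lambda b-a)$ is normal, with eigenvalues $2\lambda\pm\im$. So \eqref{cone2} implies $c_1\min_\pm|2\lambda\pm\im|^2\le1$, which is \eqref{disc}.
\end{proof}

\begin{lemma}\label{lem:sum}
For $1\le s\le8$ we have $\Sigma:=\sum_\Lambda e_{j,k}^{-1}<\frac16$.
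\end{lemma}

\begin{proof}
If $k=1$, then $j$ is even, $|j|\ge4$, and $e_{j,1}\ge j^2(j^2-1)/s$. These terms contribute at most
\[
2s\sum_{j\ge4\text{ even}}\Big(\frac1{j^2-1}-\frac1{j^2}\Big)=\Big(\frac56-\frac{\pi^2}{12}\Big)s<0.011\,s .
\]
If $k=2$, then $j$ is odd, $|j|\ge3$, and
\[
e_{j,2}=7j^2-4+\frac{j^2(j^2-1)}s+12s\ge7j^2-4+2\sqrt{12j^2(j^2-1)}\ge\frac{13}2j^2+\frac{13}2j^2 .
\]
These terms contribute at most $\frac2{13}\big(\frac{\pi^2}8-1\big)<0.036$.

If $k\ge3$, then $1+s\le\frac29(j^2+sk^2)$, so $e_{j,k}^{-1}\le\frac97s(j^2+sk^2)^{-2}$. For a positive even function $f$ that decreases on $[0,\infty)$, the sum over the integers of a fixed parity is at most $f(0)+\int_0^\infty f$. By convexity, $\sum_{k\ge3}k^{-d}\le\int_{5/2}^\infty t^{-d}dt$ for $d=3,4$. So these terms contribute at most
\[
\frac97\sum_{k\ge3}\Big(\frac1{sk^4}+\frac\pi{4\sqrt s\,k^3}\Big)\le\frac9{7\sqrt s}\Big(\frac8{375}+\frac\pi{50}\Big)<\frac{0.11}{\sqrt s}.
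\]
Altogether $\Sigma<0.011s+0.036+0.11s^{-1/2}$. The right-hand side is convex in $s$. It equals $0.157$ at $s=1$ and is less than $0.163$ at $s=8$.
\end{proof}

\subsection{A solvability condition on the separatrix}\label{sec:sep}
For $0\le h<1$, let $\gamma_h(t)=(x_h(t),y_h(t))$ be the trajectory of the vector field $\cJ$ given by
\[
\dot x=-\sin x\cos y,\qquad\dot y=\cos x\sin y,\qquad\gamma_h(0)=(\arcsin h,\pi/2).
\]
For $h>0$ it runs along the closed curve $\{\sin x\sin y=h\}\cap(0,\pi)^2$. Its period $T(h)$ is smooth on $(0,1)$ and tends to infinity as $h\to0$. For $h=0$ we have $x_0=0$ and $\tan(y_0/2)=e^t$. Thus $\gamma_0$ joins the hyperbolic points $z_-:=(0,0)$ and $z_+:=(0,\pi)$.

For $\nu>0$ we define a bounded linear functional on the H\"older space $C^{1/2}(\TT^2)$ by
\[
\cM_\nu(f):=f(z_+)-f(z_-)+\im\nu\int_\RR e^{-\im\nu t}\big(f(\gamma_0(t))-f(z_{\sgn t})\big)\,dt .
\]
It depends only on the restriction of $f$ to $\{x=0\}$. For smooth $f$, integration by parts gives
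\begin{equation}\label{Msmooth}
\cM_\nu(f)=\int_\RR e^{-\im\nu t}\frac d{dt}f(\gamma_0(t))\,dt,\qquad\cM_\nu(\cJ f)=\im\nu\,\cM_\nu(f).
\end{equation}
So $\cM_\nu$ annihilates $(\cJ-\im\nu)g$ when $g$ is smooth. We need the same conclusion for $g\in L^2$, which a priori has no trace on the separatrix.

\begin{lemma}\label{lem:melnikov}
Let $\nu>0$, $g\in L^2(\TT^2)$ and $f\in C^{1/2}(\TT^2)$. If $(\cJ-\im\nu)g=f$ in the sense of distributions, then $\cM_\nu(f)=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Resonant streamlines.} We parametrize the open cell, minus its centre, by $\gamma_h(\vartheta T(h))$ with $(h,\vartheta)\in(0,1)\times\RR/\ZZ$. In these coordinates the area element is $T(h)\,dh\,d\vartheta$, and $\cJ=T(h)^{-1}\partial_\vartheta$. The Fourier coefficients in $\vartheta$ therefore satisfy
\[
f_\ell(h)=\im\Big(\frac{2\pi\ell}{T(h)}-\nu\Big)g_\ell(h)\quad\text{for a.e. }h,
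\]
where $f_\ell$ is continuous and $g_\ell\in L^2_{\rm loc}(0,1)$. Suppose that $\nu T(h_*)=2\pi\ell$ and $f_\ell(h_*)\ne0$. Then $|g_\ell(h)|\ge c|h-h_*|^{-1}$ near $h_*$, which is not square integrable. Hence
\begin{equation}\label{resonant}
\int_0^{T(h)}e^{-\im\nu t}f(\gamma_h(t))\,dt=0\qquad\text{whenever }\nu T(h)\in2\pi\ZZ .
\end{equation}
For every large integer $\ell$ we choose $h_\ell\in(0,\frac12)$ with $\nu T(h_\ell)=2\pi\ell$. Then $h_\ell\to0$.

\textbf{Step 2. Reduction to one side of the cell.} The rotation $\varrho(x,y):=(y,\pi-x)$ preserves the vector field. It satisfies $\gamma_h(t+T(h)/4)=\varrho\gamma_h(t)$ and $\varrho z_-=z_+$. Fix $\alpha\in\{0,1,2,3\}$ and set
\[
F_\alpha:=\sum_{\beta=0}^3\im^{-\alpha\beta}f\circ\varrho^\beta,\qquad c_\pm:=F_\alpha(z_\pm).
\]
Since $F_\alpha\circ\varrho=\im^\alpha F_\alpha$, we have $c_+=\im^\alpha c_-$.

Take $\ell\equiv\alpha\pmod4$, $h=h_\ell$ and $T=T(h_\ell)$, so that $e^{\im\nu T/4}=\im^\alpha$. The integrand of \eqref{resonant} is $T$-periodic. Splitting a period into four quarters gives
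\[
\int_{-T/8}^{T/8}e^{-\im\nu t}F_\alpha(\gamma_h(t))\,dt=0 .
\]
Moreover $c_+e^{-\im\nu T/8}=c_-e^{\im\nu T/8}$, and so $\im\nu\int_{-T/8}^{T/8}e^{-\im\nu t}c_{\sgn t}\,dt=c_+-c_-$. Combining these identities, we find
\begin{equation}\label{prelimit}
c_+-c_-+\im\nu\int_{-T/8}^{T/8}e^{-\im\nu t}\big(F_\alpha(\gamma_h(t))-c_{\sgn t}\big)\,dt=0 .
\end{equation}

\textbf{Step 3. Passage to the limit.} The reflections $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(x,\pi-y)$ reverse the flow. By the first one, $\gamma_h(-T/8)$ lies on the diagonal, and $0\le x_h\le y_h\le\pi/2$ for $-T/8\le t\le0$. On this interval $\sin^2x_h\le h\le\frac12$. Therefore
\[
\frac d{dt}\log\tan(y_h/2)=\cos x_h\ge\frac12,
\]
and $x_h\le y_h\le2e^{t/2}$. Using the second reflection for $t>0$, we get
\[
|\gamma_h(t)-z_{\sgn t}|\le3e^{-|t|/2}\qquad\text{for }0<|t|\le T/8 .
\]
The integrand in \eqref{prelimit} is thus bounded by $Ce^{-|t|/4}$, uniformly in $\ell$. Since $\gamma_{h_\ell}(t)\to\gamma_0(t)$ for each $t$, dominated convergence yields $\cM_\nu(F_\alpha)=0$. This holds for all four values of $\alpha$, and $\sum_\alpha F_\alpha=4f$.
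\end{proof}

We next evaluate $\cM_\nu$ on Fourier modes. Since $\cos y_0(t)=-\tanh t$, formula \eqref{Msmooth} gives
\[
\cM_\nu(\cos y)=-\int_\RR\frac{e^{-\im\nu t}}{\cosh^2t}\,dt=-\frac{\pi\nu}{\sinh(\pi\nu/2)}\ne0 .
\]
We may therefore define $\mu_k:=\cM_\nu(\cos ky)/\cM_\nu(\cos y)$.

\begin{lemma}\label{lem:mu}
Let $0<\nu<1$. Then $\mu_0=0$, $\mu_1=1$, $\mu_2=2\im\nu$, and
\[
|\mu_k|^2\le\frac{1+2\nu^2}{1-\nu/2}\qquad\text{for all }k\ge1 .
\]
\end{lemma}

\begin{proof}
The values of $\mu_0$ and $\mu_1$ are immediate. On $\{x=0\}$ we have $\cJ\cos ky=\frac k2\big(\cos(k+1)y-\cos(k-1)y\big)$. Hence \eqref{Msmooth} gives $\mu_{k+1}-\mu_{k-1}=\frac{2\im\nu}k\mu_k$ for $k\geq1$. Writing $\mu_k=\im^{k-1}u_k$, we obtain the real recurrence
\[
u_{k+1}+u_{k-1}=\frac{2\nu}ku_k,\qquad u_0=0,\quad u_1=1,\quad u_2=2\nu .
\]
Consider the quadratic forms
\[
D_k(u,v):=u^2+v^2-\frac{2\nu}kuv=\Big(1-\frac\nu k\Big)\frac{(u+v)^2}2+\Big(1+\frac\nu k\Big)\frac{(u-v)^2}2 .
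\]
The recurrence implies $D_k(u_{k-1},u_k)=D_k(u_k,u_{k+1})$. The second expression shows that $D_k(u,v)/(1-\nu/k)$ is non-increasing in $k$ and is at least $u^2+v^2$. Thus, for $k\ge2$,
\[
u_{k-1}^2+u_k^2\le\frac{D_k(u_{k-1},u_k)}{1-\nu/k}\le\frac{D_2(1,2\nu)}{1-\nu/2}=\frac{1+2\nu^2}{1-\nu/2}.\qedhere
\]
\end{proof}

\subsection{Exclusion of embedded eigenvalues of non-positive energy}

\begin{proof}[Proof of Proposition~\ref{prop:noembedded}]
Suppose that $\lambda=\im\nu$ and $[w,w]\le0$. By \eqref{disc} we have $0<|\nu|<1$. Replacing $w$ by $\bar w$ if necessary, we assume $0<\nu<1$.

Since $H^2(\TT^2)\subset C^{1/2}(\TT^2)$, equation \eqref{eig} and Lemma~\ref{lem:melnikov} give $\cM_\nu(\phi)=0$. The Fourier series of $\phi$ converges in $H^2$, so we may apply $\cM_\nu$ term by term. This gives
\[
a+2\phi_{2,1}+4\lambda\phi_{1,2}+\sum_\Lambda\mu_k\phi_{j,k}=0 .
\]
When we insert \eqref{low}, the terms containing $b$ cancel:
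\[
a+\frac23(2\lambda b-a)-\frac{4\lambda}3(2\lambda a+b)=\frac{1-8\lambda^2}3\,a=\frac{1+8\nu^2}3\,a .
\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:mu} then yield
\begin{equation}\label{CS}
\frac{(1+8\nu^2)^2}9|a|^2\le\frac{1+2\nu^2}{1-\nu/2}\,\Sigma\,\cE .
\end{equation}
On the other hand, expanding the squares in \eqref{cone} and maximizing over $|b|$, we get
\begin{equation}\label{tail}
0\le\cE\le-(2+4\nu^2)|b|^2+16\nu|a||b|-12\nu^2|a|^2\le\frac{4\nu^2(5-6\nu^2)}{1+2\nu^2}|a|^2 .
\end{equation}
If $a=0$, this forces $b=0$, contrary to Lemma~\ref{lem:disc}. So $a\ne0$.

The polynomial $18\nu^2-8\nu+1$ is positive, which means that $5-6\nu^2\le\frac{16}3(1-\nu/2)$. By \eqref{CS}, \eqref{tail} and Lemma~\ref{lem:sum},
\[
(1+8\nu^2)^2\le9\cdot\frac{64}3\,\Sigma\,\nu^2<32\nu^2 .
\]
This says that $(1-8\nu^2)^2<0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
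For part iii), and again in Section~\ref{sec:mn}, we use that rapidly oscillating modes have small averages on streamlines.

\begin{lemma}\label{lem:RL}
There is a function $\varepsilon:\RR\to[0,1]$, with $\varepsilon(\xi)\to0$ as $|\xi|\to\infty$, that has the following property. On any torus whose periods are multiples of $2\pi$, every Fourier mode $f=e^{\im(\xi x+\eta y)}$ with $|\eta|\le\frac12$ satisfies $\|Pf\|^2\le\varepsilon(\xi)\|f\|^2$.
\end{lemma}

\begin{proof}
In the coordinates of Section~\ref{sec:sep}, $P$ is the average in $\vartheta$. Up to the direction of the flow, all cells are translates of $(0,\pi)^2$, and a translation multiplies $f$ by a constant of modulus one. We can thus take
\[
\varepsilon(\xi):=\frac1{\pi^2}\int_0^1\sup_{|\eta|\le1/2}\Big|\frac1{T(h)}\int_0^{T(h)}e^{\im(\xi x_h(t)+\eta y_h(t))}dt\Big|^2T(h)\,dh,
\]
where $\int_0^1T(h)\,dh=\pi^2$. For fixed $h$, the derivative $\dot x_h$ vanishes only twice per period. Integrating by parts away from these two times shows that the inner integral tends to zero as $|\xi|\to\infty$, uniformly in $|\eta|\le\frac12$. Dominated convergence concludes the proof.
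\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
i) Let $1\le r<\sqrt8$. Lemma~\ref{lem:pont} provides an eigenfunction of non-positive energy in $(\Ev_x\Ev_y)^{\od}$. Its eigenvalue $\lambda$ satisfies \eqref{disc}, so it is not real. It is not imaginary, by Proposition~\ref{prop:noembedded}. Since $\cL_r$ is real and reversible, $\pm\lambda$ and $\pm\bar\lambda$ are four distinct eigenvalues. We call $\lambda_r$ the one in the first quadrant.

On this subspace $N\le2$, by Lemma~\ref{lem:index}. Hence the four eigenvalues are simple there, and the subspace has no other spectrum off $\im\RR$. Lemma~\ref{lem:onequad} shows that the other subspaces have no spectrum outside $\RR\cup\im\RR$. It also gives the statement for $r\ge\sqrt8$.

ii) If $r>r_c$, Proposition~\ref{prop:rc} gives a positive eigenvalue. If $r\le r_c$, nonzero real eigenvalues are excluded in six subspaces by Lemma~\ref{lem:stable}, in $(\Odd_x\Ev_y)^{\od}$ by Proposition~\ref{prop:rc}, and in $(\Ev_x\Ev_y)^{\od}$ by the previous paragraph.

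iii) We work on the whole of $L^2_0(\TT^2)$. By \eqref{symbol} and Lemma~\ref{lem:index}, we have $q=6$ and $N\le2\sqrt{1+r^2}+2$. Fix $\theta\in(0,1)$, and apply Corollary~\ref{cor:real}~ii) to the normalized modes $e^{\im jx}$ with $0<|j|\le\sqrt\theta\,r$. Lemma~\ref{lem:RL} gives $\Nre\ge2\sqrt\theta\,r-o(r)$. Letting $\theta\to1$ proves the claim.

Finally, since $r_c<\sqrt8$, parts i) and ii) give an unstable eigenvalue for every $r\ge1$.
\end{proof}

\begin{remark}\label{rem:odd}
The proof shows that, for every $r\ge1$, there is an unstable eigenfunction supported on the frequencies with $j+k$ odd.
\end{remark}

\section{Counting the instabilities of $(m,n)$ Taylor--Green vortices}\label{sec:mn}

The $(m,n)$ vortex contains $mn$ copies of the basic pattern of four cells. We count its unstable modes by decomposing perturbations into Bloch waves.

\begin{proof}[Proof of Theorem~\ref{thm:mn}]
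\textbf{Step 1. Rescaling and upper bound.} Exchanging $x$ and $y$ swaps $m$ and $n$ and changes the sign of the linearized operator. By reversibility, we may thus assume $r:=n/m\ge1$. In the variables $(mx,ny)$ the linearized operator is $mn\,\cL_r$, where $\cL_r$ is given by \eqref{Lr} but acts on functions with periods $2\pi m$ and $2\pi n$. The negative directions correspond to the points of $\ZZ^2\setminus\{0\}$ in the open disc of radius $\sqrt{m^2+n^2}$. Lemma~\ref{lem:index} gives the upper bound.

For $(\xi,\eta)\in(\frac1m\ZZ\times\frac1n\ZZ)\cap(-\frac12,\frac12]^2$, let $\X_{\xi,\eta}$ be the closed span of the modes
\[
e^{\im((j+\xi)x+(k+\eta)y)},\qquad (j,k)\in\ZZ^2,\quad j+k\text{ odd}.
\]
These spaces are mutually orthogonal and invariant, and they consist of mean-free functions. Definition~\ref{def:rev} holds on each of them, with $\cS$ multiplying the above mode by $(-1)^k$. We shall use that an interval $[-\delta,\delta]$ contains at least $\delta n$ multiples of $1/n$.

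\textbf{Step 2. Large aspect ratios.} Let $r\ge2$ and $|\eta|\le\frac1{200}$. We apply Corollary~\ref{cor:real}~ii) on $\X_{\xi,\eta}$, with $\theta=\frac12$.

A mode counted by $q$ has $k$ odd, $j$ even and $(j+\xi)^2+r^2(k+\eta)^2\le1+r^2$. This forces $k=\pm1$ and $|j+\xi|\le1+r/10$. Hence $q\le r/5+4$.

For $\cW$ we take the normalized modes with $k=0$, $j$ odd and $|j|\le r/2$. There are at least $r/2-1$ of them, and they satisfy $(j+\xi)^2+r^2\eta^2\le\frac12(1+r^2)$. By Lemma~\ref{lem:RL}, there is an absolute constant $r_0\geq2$ such that, for $r\ge r_0$,
\[
\Nre\ge\frac r2-1-2\sum_{|j|\le r/2}\varepsilon(j+\xi)-\frac r5-4\ge\frac r4\qquad\text{on }\X_{\xi,\eta}.
\]
There are $m$ values of $\xi$ and at least $n/200$ values of $\eta$. Therefore $N_{m,n}\ge n^2/800$ when $r\ge r_0$.

\textbf{Step 3. Bounded aspect ratios.} Conjugation by $e^{\im(\xi x+\eta y)}$ turns $\cL_r|_{\X_{\xi,\eta}}$ into the operator
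\[
\cL_{r,\xi,\eta}=\big(\cJ+\im\eta\cos x\sin y-\im\xi\sin x\cos y\big)(\Id-\cK_{r,\xi,\eta}).
\]
It acts on the fixed space of functions in $L^2(\TT^2)$ with frequencies $j+k$ odd, and $\cK_{r,\xi,\eta}$ has symbol
\[
\frac{1+r^2}{(j+\xi)^2+r^2(k+\eta)^2}.
\]
This definition makes sense for all real $r\ge1$ and $|\xi|,|\eta|\le\frac12$. The frequency $(0,0)$ is absent, so $\cL_{r,\xi,\eta}-\cJ$ is bounded and depends continuously on $(r,\xi,\eta)$ in operator norm.

By Remark~\ref{rem:odd}, $\cL_{r,0,0}$ has an isolated unstable eigenvalue for each $r\in[1,r_0]$. Its Riesz projection varies continuously under bounded perturbations. Hence $\cL_{r',\xi,\eta}$ has an unstable eigenvalue for all $(r',\xi,\eta)$ near $(r,0,0)$. By compactness of $[1,r_0]$, there is $\delta\in(0,\frac12)$ such that this holds whenever $1\le r'\le r_0$ and $|\xi|,|\eta|\le\delta$. Therefore $N_{m,n}\ge\delta^2mn\ge\delta^2n^2/r_0$ when $r\le r_0$.

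Since $n^2\ge\frac12(m^2+n^2)$, Steps 2 and 3 prove the lower bound.
\end{proof}

\end{document}
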